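\documentclass[a4paper,11pt]{amsart}

\usepackage[a4paper, margin=2cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\C}{\mathbf{C}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\defi}[1]{{\bf #1}}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{Entangled pure states and local hidden variables}
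\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct entangled pure states of an infinite spin chain that admit a local hidden variable model for all measurements. This answers a question of van Luijk, Schwonnek, Stottmeister and Werner. We deduce that Gisin's theorem holds for a pair of separable $C^*$-algebras if and only if one of them is of type I.
\end{abstract}
\maketitle

Gisin's theorem \cite{Gis91,GP92} says that every entangled vector in a tensor product of two Hilbert spaces violates a Bell inequality. Systems with infinitely many degrees of freedom have pure states that do not come from such a tensor product, and this note is about them. We start with the definitions.

Let $\cA$ and $\cB$ be unital $C^*$-algebras, the observables of Alice and Bob, and let $\cA\otimes\cB$ be their minimal tensor product. A state on $\cA\otimes\cB$ is \defi{entangled} if it is not in the weak-$*$ closed convex hull of the product states. By Milman's theorem, a pure state is entangled as soon as it is not a product. A \defi{POVM} is a finite family of positive elements with sum $1$. A state $\omega$ is \defi{Bell local} if, for any finite families of POVMs $(E^x_a)_a\subset \cA$ and $(F^y_b)_b\subset\cB$, one can write
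\[ \omega(E^x_a\otimes F^y_b)=\sum_\lambda \mu(\lambda)\, p_\lambda(a|x)\, p'_\lambda(b|y)\]
for probability distributions $\mu$, $p_\lambda(\cdot|x)$ and $p'_\lambda(\cdot|y)$. In other words, $\omega$ satisfies all Bell inequalities, with any number of settings and outcomes.

Let $\cD=\bigotimes_{n\geq 1}M_2(\C)$, so that $\cD\otimes\cD$ describes the two halves of a chain of qubits. Gisin's theorem fails for this system.

\begin{theorem}\label{thm:main}
There is an entangled pure state on $\cD\otimes \cD$ that is Bell local. In fact, entangled pure states form a dense $G_\delta$ subset of the set of Bell local states, for the weak-$*$ topology.
\end{theorem}

Entangled \emph{mixed} states with a local model were found by Werner \cite{Wer89} for projective measurements, and by Barrett \cite{Bar02} for POVMs. For infinite systems, the classical results go in the opposite direction: violation of the CHSH inequality is generic in quantum field theory \cite{SW87,HC00}. The entanglement of pure states of spin chains was studied in \cite{KMSW06}, mainly under the assumption of Haag duality. Van Luijk, Schwonnek, Stottmeister and Werner call a pure state \emph{wild} when the factors generated by $\cA$ and $\cB$ in its GNS representation are not of type I, and they ask in \cite[Section 6]{vLSSW24} whether all wild pure states violate the CHSH inequality. The following von Neumann algebraic version of Theorem~\ref{thm:main} shows that they need not violate any Bell inequality at all.

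\begin{theorem}\label{thm:mainvN}
There are commuting hyperfinite II$_1$ factors $\cM,\cN\subset B(\cH)$ that together generate $B(\cH)$, and a unit vector $\xi\in\cH$, such that all correlations $\langle E^x_aF^y_b\xi,\xi\rangle$ with POVMs in $\cM$ and $\cN$ satisfy all Bell inequalities.
\end{theorem}

We can also say exactly for which systems Gisin's theorem is true.

\begin{theorem}\label{thm:typeI}
For separable unital $C^*$-algebras $\cA$ and $\cB$, the following are equivalent.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\cA$ or $\cB$ is of type I.
\item Every entangled pure state on $\cA\otimes\cB$ violates the CHSH inequality.
\item No entangled pure state on $\cA\otimes\cB$ is Bell local.
\end{enumerate}
\end{theorem}

A Bell local state can become nonlocal after local filtering \cite{Pop95}, or when several copies are measured jointly \cite{Pal12}; mixed entangled states that resist filtering were found in \cite{HQB16}. Our examples resist both operations. For every $k$ we obtain an entangled pure state $\omega$ such that $\omega^{\otimes k}$ has a local model for $k$ successive rounds of measurements, and Bob's part of the model is even quantum mechanical: Alice cannot \emph{steer} him (Theorem~\ref{thm:generic}). The state depends on $k$. We do not know whether one state can work for all $k$; by restriction, this would give a finite-dimensional entangled state all of whose tensor powers are Bell local.

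The idea is to purify larger and larger finite pieces of the chain. Each purification is encrypted by a random Pauli operator, and the key is stored further along the chain in observables that local measurements hardly see. This is a form of quantum data hiding \cite{TDL01,HLSW04}, and attaching hiding states as flags to entangled states is an idea from \cite{HHHO05}. Hiding in the usual sense only gives correlations that are \emph{close} to local ones. The main point here is to get an \emph{exact} local model. For this we prove a Hilbert--Schmidt criterion (Proposition~\ref{prop:criterion}), and check it for the tensor powers of a random matrix (Proposition~\ref{prop:hiding}).

\section{Local hidden states}

Fix an integer $k\geq 1$. Given nonempty finite sets $X$ of settings and $A$ of outcomes, a \defi{history} of length $t$ is a word $w=x_1a_1\cdots x_ta_t$ with $x_i\in X$ and $a_i\in A$. A \defi{$k$-round measurement} in $\cA$ is a family of positive elements $E_w\in\cA$, indexed by the histories of length at most $k$, such that $E_\emptyset=1$ and
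\begin{equation}\label{eq:tree}
\sum_{a\in A}E_{wxa}=E_w\qquad\text{for all $x\in X$ and all $w$ of length $<k$}.
\end{equation}
For $k=1$ this is a finite family of POVMs. Any adaptive sequence of $k$ quantum instruments gives a $k$-round measurement, $E_w$ being the effect of the history $w$. A \defi{response function} is a $k$-round measurement in $\C$.

By a \defi{form} we mean a bilinear map $\omega\colon\cA\times\cB\to\C$, and we regard functionals on $\cA\otimes\cB$ as forms. We say that $\omega$ is \defi{$k$-local} if, for all $k$-round measurements $E$ in $\cA$ and $F$ in $\cB$, the array $\omega(E_w,F_v)$ is a nonnegative linear combination of arrays $p_wp'_v$, where $p,p'$ are response functions. We say that $\omega$ is \defi{$k$-unsteerable} if, for every $k$-round measurement $E$ in $\cA$, there are finitely many response functions $p^\lambda$ and positive functionals $\sigma_\lambda$ on $\cB$ such that
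\begin{equation}\label{eq:LHS}
\omega(E_w,b)=\sum_\lambda p^\lambda_w\,\sigma_\lambda(b)\qquad\text{for all $w$ and all $b\in\cB$}.
\end{equation}
These notions correspond to the time-ordered local models of \cite{GWC14} and, for $k=1$, to the local hidden state models of \cite{WJD07}.

A $k$-unsteerable form is $k$-local, because $v\mapsto\sigma_\lambda(F_v)$ is a nonnegative multiple of a response function. A $k$-local state is Bell local. If $k\geq2$ it remains Bell local after local filtering, since the filters can be used as the first round. We shall use the following facts, which hold both for $k$-local and for $k$-unsteerable forms.
\begin{enumerate}[label=(\alph*)]
\item\label{it:cone} They form a convex cone that is closed under pointwise convergence.
\item\label{it:maps} If $\omega$ is such a form, so is $(a,b)\mapsto\omega(\Phi(a),\Psi(b))$ for any unital positive maps $\Phi\colon \cA_1\to\cA$ and $\Psi\colon\cB_1\to\cB$.
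\end{enumerate}
Indeed, for given $X$ and $A$ the response functions form a polytope, so in both definitions it is enough to use its finitely many vertices. This gives \ref{it:cone}; for \eqref{eq:LHS}, use the Banach--Alaoglu theorem and the equality $\sum_\lambda\|\sigma_\lambda\|=\omega(1,1)$. It also shows that the sum in \eqref{eq:LHS} may be replaced by an integral. Fact \ref{it:maps} holds because unital positive maps preserve $k$-round measurements.

We write $\tau$ for the tracial state of any matrix algebra or UHF algebra, $\Tr$ for the usual trace of matrices, and $\|y\|_{\HS}=\Tr(y^*y)^{1/2}$. An element $h$ of a tensor product of two such algebras is identified with the form $(a,b)\mapsto\tau(h(a\otimes b))$. By \ref{it:maps} applied to conditional expectations, if $h$ is $k$-local or $k$-unsteerable, it remains so when tensor factors are added on either side. For $h\in M_m\otimes M_n$, define
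\[ \|h\|_\vee=\sup\big\{\|(\varphi\otimes\id)(h)\|_{\HS} : \varphi\in M_m^*,\ \|\varphi\|\leq1\big\}.\]
Note that the Hilbert--Schmidt norm is not normalized, so $\|h\|_\vee$ does change if a tensor factor is added on Bob's side.

\begin{proposition}\label{prop:criterion}
If $h\in M_m\otimes M_n$ is self-adjoint and $\|h\|_\vee\leq \frac{1}{4(2k+1)}$, then $1+h$ is $k$-unsteerable.
\end{proposition}

The operator $1+h$ is not assumed to be positive, and in our application it will usually be far from positive. As in Werner's model \cite{Wer89}, the hidden variable is a random vector on Bob's side. Let $g$ be a standard complex Gaussian vector in $\C^n$, so that $\E[gg^*]=1$.

\begin{lemma}\label{lem:khintchine}
For every self-adjoint $y\in M_n$ there is a real measurable function $f$ on $\C^n$ such that $|f|\leq4\|y\|_{\HS}$ and $\E[f(g)gg^*]=y$.
\end{lemma}
\begin{proof}
The set $\{\E[f(g)gg^*] : -4\leq f\leq4\}$ is convex and compact. By the Hahn--Banach theorem, it suffices to show that $4\E|\langle zg,g\rangle|\geq\|z\|_{\HS}$ for every self-adjoint $z$. If the $\lambda_i$ are the eigenvalues of $z$, then $\langle zg,g\rangle$ has the law of $\sum_i\lambda_i\zeta_i$, where the $\zeta_i$ are independent exponential variables of mean $1$. Let $(\zeta_i')$ be an independent copy of $(\zeta_i)$, and let the $\varepsilon_i$ be independent uniform signs. Since $\zeta_i-\zeta_i'$ has the law of $\varepsilon_i\zeta_i$, the inequalities of Jensen and Khintchine give
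\[ 2\E\Big|\sum_i\lambda_i\zeta_i\Big|\geq\E\Big|\sum_i\lambda_i\varepsilon_i\zeta_i\Big|\geq\E\Big|\sum_i\lambda_i\varepsilon_i\Big|\geq\frac{1}{\sqrt3}\|z\|_{\HS}.\qedhere\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:criterion}]
Let $E$ be a $k$-round measurement in $M_m$, and let $p_w=\tau(E_w)$. If $p_w=0$ then $E_w=0$, and we omit such histories from the sums below. Otherwise $\varphi_w=\tau(E_w\,\cdot)/p_w$ is a state, and we put $h_w=(\varphi_w\otimes\id)(h)$. These matrices are self-adjoint, and
\begin{equation}\label{eq:assemblage}
\tau\big((1+h)(E_w\otimes b)\big)=p_w\,\tau\big((1+h_w)b\big),\qquad \sum_a\frac{p_{wxa}}{p_w}h_{wxa}=h_w.
\end{equation}
By Lemma~\ref{lem:khintchine}, there are real functions $f_w$ with $|f_w|\leq\frac1{2k+1}$ and $\E[f_w(g)gg^*]=h_w$. They need not satisfy the same linear relations as the $h_w$, so we recenter them. Define $\tilde f_\emptyset=f_\emptyset$ and
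\[ \tilde f_{wxa}=\tilde f_w+f_{wxa}-\sum_{a'}\frac{p_{wxa'}}{p_w}f_{wxa'}.\]
By induction on the length $t$ of $w$, and by the second equality in \eqref{eq:assemblage}, we have
\[ |\tilde f_w|\leq\frac{2t+1}{2k+1}\qquad\text{and}\qquad\E[\tilde f_w(g)gg^*]=h_w.\]
Put $s_w(g)=p_w(1+\tilde f_w(g))$, and $s_w(g)=0$ if $p_w=0$. These numbers are nonnegative and satisfy \eqref{eq:tree}, and $s_\emptyset(g)>0$. So $w\mapsto s_w(g)/s_\emptyset(g)$ is a response function for every $g$. Finally, by \eqref{eq:assemblage},
\[ \tau\big((1+h)(E_w\otimes b)\big)=\E\big[s_w(g)\,\tau(gg^*b)\big],\]
which is the integral form of \eqref{eq:LHS}.
\end{proof}

We now need observables that are of constant size in $L_2(\tau)$ but have very small norm $\|\cdot\|_\vee$. When we take tensor products of bipartite operators, we always group Alice's factors together and Bob's factors together.

\begin{proposition}\label{prop:hiding}
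For every $\varepsilon>0$ there are powers of two $d,q$ and a self-adjoint contraction $\theta\in M_d\otimes M_q$ such that
\begin{equation}\label{eq:theta}
(\tau\otimes\id)(\theta)=0,\qquad(\id\otimes\tau)(\theta)=0,\qquad\tau(\theta^2)\geq\frac1{10},
\end{equation}
and $\|\theta^{\otimes j}\|_\vee\leq\varepsilon$ for $1\leq j\leq k$.
\end{proposition}

For $j=1$ this is close to the Hilbert--Schmidt estimate used in \cite{ASW11} for Hastings' counterexample. For general $j$ we use moments, exploiting as in \cite{HT99} the positivity of the weights in Wick's formula.

A \defi{GUE matrix} of size $d$ is a centered Gaussian self-adjoint matrix $X$ with $\E[X_{st}X_{s't'}]=\frac1d\delta_{st'}\delta_{ts'}$. Thus $\E[X\otimes X]$ is $\frac1d$ times the flip. As $d\to\infty$ we have $\tau(X)\to0$ and $\tau(X^2)\to1$ in probability. We also have (see \cite[Section 6.2]{AS17})
\begin{equation}\label{eq:GUE}
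\Prob(\|X\|\geq2+t)\leq2e^{-dt^2/2}\qquad(t>0).
\end{equation}

\begin{lemma}\label{lem:wick}
Fix $r,j\geq1$ and a tensor $c=(c_{i_1\dots i_j})\in(\C^r)^{\otimes j}$ of Euclidean norm $1$. Let $X_1,\dots,X_r$ be independent GUE matrices of size $d$, and
\[ Z=\sum_{i_1,\dots,i_j}c_{i_1\dots i_j}X_{i_1}\otimes\dots\otimes X_{i_j}.\]
Then $\|Z\|\leq5^j+\frac12$ with probability tending to $1$ as $d\to\infty$.
\end{lemma}
\begin{proof}
Recall that the Wick product of centered jointly Gaussian variables $\gamma_1,\dots,\gamma_j$ is
\[ \sum_{\kappa}(-1)^{|\kappa|}\prod_{\{s,t\}\in\kappa}\E[\gamma_s\gamma_t]\prod_{s\text{ unpaired}}\gamma_s,\]
where $\kappa$ runs over the partial pairings of $\{1,\dots,j\}$. The expectation of a product of Wick products is the sum of the products of covariances over all complete pairings in which no pair lies inside one factor \cite[Theorems 3.4 and 3.12]{Jan97}.

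Let $W$ be obtained from $Z$ by replacing each entry of each $X_{i_1}\otimes\dots\otimes X_{i_j}$ by the corresponding Wick product. Then $Z-W$ is a sum of a bounded number of terms. Each of them is a bounded multiple of a tensor product of some $X_i$'s and at least one factor $\E[X_1\otimes X_1]$, which has norm $\frac1d$. So $\|Z-W\|\to0$ in probability.

For an integer $m\geq1$, expanding the trace gives
\[ \E\Tr\big((W^*W)^m\big)=\sum_\pi \beta(\pi)\,c(\pi).\]
Here $\pi$ runs over the pairings of $\{1,\dots,2m\}\times\{1,\dots,j\}$ in which paired elements have different first coordinates. The number $c(\pi)$ is the contraction along $\pi$ of the $2m$ tensors $\bar c,c,\dots,\bar c,c$. The weight $\beta(\pi)$ is the contribution of $\pi$ to the ordinary Wick expansion of $\E\Tr((X_1^{\otimes j})^{2m})$. All contributions to that expansion are nonnegative, because the covariances of the entries are.

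By the Cauchy--Schwarz inequality, the contraction of two tensors along all their common indices has Euclidean norm at most the product of their norms. Since $\pi$ never pairs two indices of the same tensor, we can contract the $2m$ tensors one after the other, and we get $|c(\pi)|\leq1$. Therefore
\[ \E\|W\|^{2m}\leq\E\Tr\big((X_1^{\otimes j})^{2m}\big)\leq d^j\,\E\|X_1\|^{2mj}.\]
Take $m=\lceil\log_2d\rceil$. By \eqref{eq:GUE}, $(\E\|X_1\|^{2mj})^{1/(2mj)}\leq2+O(\sqrt{mj/d})\leq3$ for large $d$. So $\E\|W\|^{2m}\leq18^{mj}$, and $\Prob(\|W\|\geq5^j)\leq(18/25)^{mj}\to0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:hiding}]
Fix a power of two $q$ with $4/\sqrt q\leq\min(\varepsilon,1)$, and let $r=q^2-1$. Let $u_0=1,u_1,\dots,u_r$ be the Pauli operators in $M_q$. They are self-adjoint unitaries, orthonormal in $L_2(\tau)$. Let $X_0,\dots,X_r$ be independent GUE matrices of size $d$, and put
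\[ Y_i=X_i-\tau(X_i),\qquad\theta=\frac1{3q}\sum_{i=1}^rY_i\otimes u_i.\]
We let $d\to\infty$ along the powers of two, and write $o(1)$ for terms that tend to $0$ in probability. Both partial traces of $\theta$ vanish, and $\tau(\theta^2)=\frac{q^2-1}{9q^2}+o(1)$, where $\frac{q^2-1}{9q^2}>\frac1{10}$. The matrix $\frac1q\sum_{i=0}^rX_i\otimes u_i$ is a GUE matrix of size $dq$. So \eqref{eq:GUE} gives $\|3\theta\|\leq2+\frac2q+o(1)$. Hence, with probability tending to $1$, $\theta$ is a contraction satisfying \eqref{eq:theta}.

For each $j\leq k$, choose a finite $\frac12$-net in the unit sphere of $(\C^r)^{\otimes j}$. By Lemma~\ref{lem:wick} and since $\|X_i-Y_i\|=o(1)$, with probability tending to $1$ the linear map
\[ c\mapsto\sum c_{i_1\dots i_j}Y_{i_1}\otimes\dots\otimes Y_{i_j}\]
is bounded by $6^j$ on this net. Its norm is then at most $2\cdot6^j\leq12^j$. By duality, every functional $\varphi$ of norm at most $1$ on $M_d^{\otimes j}$ satisfies
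\[ \|(\varphi\otimes\id)(\theta^{\otimes j})\|_{\HS}=\frac{q^{j/2}}{(3q)^j}\Big(\sum_{i_1,\dots,i_j}|\varphi(Y_{i_1}\otimes\dots\otimes Y_{i_j})|^2\Big)^{1/2}\leq\Big(\frac4{\sqrt q}\Big)^j\leq\varepsilon.\qedhere\]
\end{proof}

\section{Application to spin chains}

In this section $k$ is fixed, and the word \defi{classical} stands either for ``$k$-unsteerable'' throughout or for ``$k$-local'' throughout. If $\omega$ is a state on $\cD\otimes\cD$, we view $\omega^{\otimes k}$ as a form on $\cD^{\otimes k}\times\cD^{\otimes k}$.

\begin{theorem}\label{thm:generic}
Let $\cL$ be the weak-$*$ compact set of all states $\omega$ on $\cD\otimes\cD$ such that $\omega^{\otimes k}$ is classical. The entangled pure states of $\cD\otimes\cD$ that belong to $\cL$ form a dense $G_\delta$ subset of $\cL$.

Moreover, for every $\varepsilon>0$, the set $\cL$ contains an entangled pure state $\omega$ whose two marginals are equal to $\tau$ and such that
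\begin{equation}\label{eq:close}
|\omega(a\otimes b)-\tau(a)\tau(b)|\leq\varepsilon\,\tau(a)\tau(b)\qquad\text{for all positive }a,b\in\cD.
\end{equation}
\end{theorem}

A \defi{block} is the matrix subalgebra of $\cD\otimes\cD$ generated by finitely many qubits of Alice and finitely many qubits of Bob. A \defi{density} is a positive element $\rho$ of some block with $\tau(\rho)=1$. We call it \defi{admissible} if $\rho^{\otimes k}-c$ is classical for some scalar $c>0$. For example, $\rho=1$ is admissible. If $\rho$ lies in the block $\cC$, a \defi{$\cC$-extension} of $\rho$ is a density $\rho'$ such that the states $\tau(\rho\,\cdot)$ and $\tau(\rho'\,\cdot)$ agree on $\cC$, on $\cD\otimes1$ and on $1\otimes\cD$. An operator is \defi{outside} $\cC$ if it lies in a block that shares no qubit with $\cC$.

The results of the previous section enter only through the following lemma.

\begin{lemma}\label{lem:step}
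Let $\rho$ be an admissible density in a block $\cC$, let $z\in\cC$ satisfy $0\leq z\leq\rho$, and let $\delta>0$. There is a self-adjoint contraction $\theta$ outside $\cC$, satisfying \eqref{eq:theta}, such that $\rho+z\theta$ is an admissible $\cC$-extension of $\rho$ and
\begin{equation}\label{eq:small}
|\tau(z\theta(a\otimes b))|\leq\delta\,\tau(a)\tau(b)\qquad\text{for all positive }a,b\in\cD.
\end{equation}
\end{lemma}
\begin{proof}
Take $\theta$ from Proposition~\ref{prop:hiding}, for some $\varepsilon$ to be chosen, and place it outside $\cC$. Then $\rho+z\theta=(\rho-z)+z(1+\theta)$ is positive. It is a $\cC$-extension of $\rho$ because the partial traces of $\theta$ vanish.

Let $c>0$ be such that $\rho^{\otimes k}-c$ is classical. For $S\subset\{1,\dots,k\}$, let $z_S\in\cC^{\otimes k}$ be the tensor product with $z$ in the positions of $S$ and $\rho$ in the others. Let $\theta_S$ be the tensor product with $\theta$ in the positions of $S$ and $1$ in the others. Then
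\begin{equation}\label{eq:expand}
(\rho+z\theta)^{\otimes k}-2^{-k}c=(\rho^{\otimes k}-c)+\sum_{S\neq\emptyset}\big(2^{-k}c+z_S\theta_S\big).
\end{equation}
If $x$ is a matrix on Alice's side and $y$ a matrix on Bob's side, the definition of $\|\cdot\|_\vee$ gives
\[ \|(x\otimes y)\otimes h\|_\vee\leq\|x\|\,\|y\|_{\HS}\,\|h\|_\vee.\]
Writing $z_S$ and $z$ as sums of elementary tensors, we find a constant $K$, independent of $\varepsilon$, such that $\|z_S\otimes\theta^{\otimes|S|}\|_\vee\leq K\varepsilon$ for all $S\neq\emptyset$, and $\|z\otimes\theta\|_\vee\leq K\varepsilon$.

For $\varepsilon$ small enough, Proposition~\ref{prop:criterion} shows that each $2^{-k}c+z_S\otimes\theta^{\otimes|S|}$ is $k$-unsteerable. So is $2^{-k}c+z_S\theta_S$, which is the same operator in a larger algebra. By \ref{it:cone} and \eqref{eq:expand}, the density $\rho+z\theta$ is admissible. Finally, $|(\varphi\otimes\psi)(h)|\leq\|h\|_\vee$ for all states $\varphi$ and $\psi$, so \eqref{eq:small} holds as soon as $K\varepsilon\leq\delta$.
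\end{proof}

By repeating this step, we can store any classical label in the chain without losing admissibility.

\begin{lemma}\label{lem:record}
Let $\rho=\sum_{j=1}^J\rho_j$ be an admissible density, where the $\rho_j$ are positive elements of a block $\cC$, and let $\varepsilon>0$. There are densities $\eta_j$ and pairwise orthogonal projections $e_j$, all outside $\cC$, such that $\sum_j\rho_j\eta_j$ is an admissible $\cC$-extension of $\rho$ and $\tau(\eta_je_j)\geq1-\varepsilon$ for every $j$.
\end{lemma}
\begin{proof}
Fix an integer $L\geq400J/\varepsilon$. For each $j$ in turn, apply Lemma~\ref{lem:step} $L$ times, taking for $z$ the current $j$-th summand, and enlarging the block after each application. One application multiplies the $j$-th summand by $1+\theta_{j,l}$ and leaves the other summands unchanged. We end up with an admissible $\cC$-extension $\sum_j\rho_j\eta_j$, where
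\[ \eta_j=\prod_{l=1}^L(1+\theta_{j,l}).\]
The $\theta_{i,l}$ act on disjoint sets of qubits. So they commute, and they are independent random variables in the state $\tau(\eta_j\,\cdot)$. In this state, $T_i=\frac1L\sum_l\theta_{i,l}$ has variance at most $\frac1L$. By \eqref{eq:theta}, its mean is at least $\frac1{10}$ if $i=j$, and is $0$ otherwise. Let $e_j$ be the joint spectral projection of the event that $T_j>\frac1{20}$ and $T_i\leq\frac1{20}$ for all $i\neq j$. These projections are pairwise orthogonal, and Chebyshev's inequality gives $\tau(\eta_je_j)\geq1-400J/L$.
\end{proof}

Purity will come from projections that excise the state, in the sense of \cite{AAP86}.

\begin{lemma}\label{lem:excision}
Let $\rho$ be an admissible density in a block $\cC$, and let $\varepsilon>0$. There are an admissible $\cC$-extension $\rho'$ of $\rho$ and a projection $P$ in some block such that
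\[ \tau(\rho'P)\geq1-\varepsilon\qquad\text{and}\qquad PxP=\tau(\rho x)P\quad\text{for all }x\in\cC.\]
\end{lemma}
\begin{proof}
Identify $\cC$ with $M_D$, and add qubits to obtain a block $\widetilde\cC=\cC\otimes M_D$. Let $v\in\C^D\otimes\C^D$ be a unit vector with $\langle(x\otimes1)v,v\rangle=\tau(\rho x)$ for all $x\in\cC$. Let $u_1,\dots,u_{D^2}$ be the Pauli operators of $M_D$, and $P_j\in\widetilde\cC$ the rank one projection onto $(1\otimes u_j)v$. Since $\sum_ju_jyu_j=D\Tr(y)1$ for $y\in M_D$, and $(\id\otimes\Tr)(vv^*)=\rho/D$, we have
\[ \sum_jP_j=\rho\qquad\text{and}\qquad P_jxP_j=\tau(\rho x)P_j\quad(x\in\cC).\]
Apply Lemma~\ref{lem:record} to this decomposition in the block $\widetilde\cC$, and put $\rho'=\sum_jP_j\eta_j$ and $P=\sum_jP_je_j$. The $e_j$ are pairwise orthogonal and commute with $\widetilde\cC$. So $P$ is a projection, and $PxP=\sum_jP_jxP_je_j=\tau(\rho x)P$ for $x\in\cC$. Moreover,
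\[ \tau(\rho'P)=\sum_{i,j}\tau(P_iP_j)\tau(\eta_ie_j)\geq\sum_j\tau(P_j)\tau(\eta_je_j)\geq1-\varepsilon.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:generic}]
Let $\rho_0$ be an admissible density in a block $\cC_0$. We first construct an entangled pure state in $\cL$ that agrees with $\tau(\rho_0\,\cdot)$ on $\cC_0$ and has the same marginals.

By Lemma~\ref{lem:excision}, we can choose inductively increasing blocks $\cC_n$ with dense union, admissible densities $\rho_n\in\cC_n$ and projections $P_n\in\cC_{n+1}$ such that $\rho_{n+1}$ is a $\cC_n$-extension of $\rho_n$, and
\[ \tau(\rho_{n+1}P_n)\geq1-2^{-n},\qquad P_nxP_n=\tau(\rho_nx)P_n\quad(x\in\cC_n).\]
The states $\tau(\rho_n\,\cdot)$ converge weak-$*$ to a state $\omega$, which agrees with $\tau(\rho_n\,\cdot)$ on $\cC_n$ and has the same marginals as $\tau(\rho_0\,\cdot)$. Each $\rho_n^{\otimes k}$ is classical, so $\omega\in\cL$ by \ref{it:cone}.

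Suppose that $\omega=\frac12(\psi+\psi')$ for two states $\psi,\psi'$. Then $\psi(1-P_n)\leq2\omega(1-P_n)\leq2^{1-n}$. For $x\in\cC_m$ and $n\geq m$, the Cauchy--Schwarz inequality gives
\[ |\psi(x)-\omega(x)\psi(P_n)|=|\psi(x-P_nxP_n)|\leq2\|x\|\,\psi(1-P_n)^{1/2}.\]
Letting $n\to\infty$, we get $\psi=\omega$. So $\omega$ is pure. The marginal of $\omega$ on Alice's side is the tensor product of a state on finitely many qubits with the trace on the others, so it is not pure. Since a pure product state has pure marginals, $\omega$ is entangled.

Next we prove density. Let $\omega_0\in\cL$, let $\cC_0$ be a block, and let $\rho\in\cC_0$ be the density of the restriction of $\omega_0$. For $0<t<1$ put $\rho_0=(1-t)\rho+t$. Then $\rho_0^{\otimes k}-t^k$ is a nonnegative combination of tensor products of copies of $\rho$ and $1$. Each of these is classical, by \ref{it:maps} applied to $\omega_0^{\otimes k}$ and to trace-preserving conditional expectations. So $\rho_0$ is admissible, and the construction gives an entangled pure state in $\cL$ whose restriction to $\cC_0$ is at distance at most $2t$ from that of $\omega_0$. This proves density. The $G_\delta$ property holds because the pure states of a separable unital $C^*$-algebra form a $G_\delta$ set, and the product states form a closed set.

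For the last assertion, start from $\rho_0=1$. The construction is then a single infinite sequence of applications of Lemma~\ref{lem:step}. If we take $\delta=2^{-i}\varepsilon$ in the $i$-th one, \eqref{eq:close} follows by summing the inequalities \eqref{eq:small}.
\end{proof}

\section{Application to general bipartite systems}

Theorem~\ref{thm:main} is the case of $1$-local forms in Theorem~\ref{thm:generic}. The two other results of the introduction also hold with $k$ copies and $k$ rounds. We begin with Theorem~\ref{thm:mainvN}.

\begin{corollary}\label{cor:factors}
For every $k$, there are commuting hyperfinite II$_1$ factors $\cM,\cN\subset B(\cH)$ that generate $B(\cH)$, and a unit vector $\xi$ that is tracial for both, such that the form $(a,b)\mapsto\langle ab\,\xi^{\otimes k},\xi^{\otimes k}\rangle$ on $\cM^{\overline\otimes k}\times\cN^{\overline\otimes k}$ is $k$-unsteerable.
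\end{corollary}
\begin{proof}
By Theorem~\ref{thm:generic}, there is a pure state $\omega$ with tracial marginals such that $\omega^{\otimes k}$ is $k$-unsteerable. Let $(\pi,\cH,\xi)$ be its GNS representation, $\cM=\pi(\cD\otimes1)''$ and $\cN=\pi(1\otimes\cD)''$. Since $\pi$ is irreducible, these algebras generate $B(\cH)$, and so they are factors. They are hyperfinite and infinite-dimensional, and $\xi$ defines a normal tracial state on each, so they are of type II$_1$.

Let $\Phi_n$ and $\Psi_n$ be the trace-preserving conditional expectations from $\cM^{\overline\otimes k}$ and $\cN^{\overline\otimes k}$ onto the algebra of the first $n$ qubits of each copy. They converge pointwise to the identity in the $L_2$-norm, so
\[ \langle ab\,\xi^{\otimes k},\xi^{\otimes k}\rangle=\lim_n\langle\Psi_n(b)\xi^{\otimes k},\Phi_n(a^*)\xi^{\otimes k}\rangle=\lim_n\omega^{\otimes k}(\Phi_n(a),\Psi_n(b)).\]
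We conclude by \ref{it:cone} and \ref{it:maps}.
\end{proof}

Haag duality $\cN=\cM'$ necessarily fails here. Otherwise $\xi$ would be the trace vector in the standard representation of $\cM$, and it would violate the CHSH inequality maximally. See \cite{vL25} for the operational meaning of Haag duality.

To pass from $\cD$ to other algebras we use Glimm's theorem \cite{Gli61}, in the following form \cite[Theorem 6.7.3]{Ped79}. If a separable unital $C^*$-algebra $\cA$ is not of type I, there is a closed projection $e\in\cA^{**}$ such that $e\cA e$ is a $C^*$-subalgebra of $\cA^{**}$ isomorphic to $\cD$. Here \emph{closed} means that $1-e$ is the supremum of an increasing net of positive elements of $\cA$.

\begin{corollary}\label{cor:nontypeI}
Let $\cA$ and $\cB$ be separable unital $C^*$-algebras, neither of type I. For every $k$, there is an entangled pure state on $\cA\otimes\cB$ whose $k$-th tensor power is $k$-unsteerable.
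\end{corollary}
\begin{proof}
Let $e\in\cA^{**}$ and $f\in\cB^{**}$ be given by Glimm's theorem. Then $\Phi(a)=eae$ and $\Psi(b)=fbf$ are unital completely positive maps onto $\cD$. Let $\omega$ be an entangled pure state on $\cD\otimes\cD$ such that $\omega^{\otimes k}$ is $k$-unsteerable, and put $\widetilde\omega=\omega\circ(\Phi\otimes\Psi)$. By \ref{it:maps}, $\widetilde\omega^{\otimes k}$ is $k$-unsteerable. Since $\Phi$ and $\Psi$ are onto, $\widetilde\omega$ is not a product state. It remains to see that it is pure.

Suppose that $\widetilde\omega=\frac12(\psi_1+\psi_2)$ for two states $\psi_1,\psi_2$. The GNS construction for $\psi_1$ gives commuting normal representations $\pi_\cA$ of $\cA^{**}$ and $\pi_\cB$ of $\cB^{**}$, and a unit vector $\xi$. Let $(a_i)$ be a net of positive elements of $\cA$ increasing to $1-e$. Then $\Phi(a_i)=0$, so $\psi_1(a_i\otimes1)=0$, and therefore $\pi_\cA(e)\xi=\xi$. In the same way $\pi_\cB(f)\xi=\xi$. On the range of $\pi_\cA(e)\pi_\cB(f)$ we have commuting unital representations of $e\cA e$ and $f\cB f$. As $\cD$ is nuclear, they define a representation of $\cD\otimes\cD$. The vector state $\omega_1$ of $\xi$ in this representation satisfies $\psi_1=\omega_1\circ(\Phi\otimes\Psi)$. Similarly $\psi_2=\omega_2\circ(\Phi\otimes\Psi)$ for a state $\omega_2$. By surjectivity $\omega=\frac12(\omega_1+\omega_2)$. Hence $\omega_1=\omega_2$ and $\psi_1=\psi_2$.
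\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:typeI}]
The implication (ii)$\Rightarrow$(iii) is clear, and (iii)$\Rightarrow$(i) follows from Corollary~\ref{cor:nontypeI}. The implication (i)$\Rightarrow$(ii) is the usual Gisin theorem. Indeed, in the GNS representation $(\pi,\cH,\xi)$ of a pure state, $\pi(\cA\otimes1)''$ and $\pi(1\otimes\cB)''$ are commuting factors that generate $B(\cH)$. If one of them is of type I, then $\cH=\cH_1\otimes\cH_2$ and they are $B(\cH_1)\otimes1$ and $1\otimes B(\cH_2)$. If the state is entangled, $\xi$ has at least two nonzero Schmidt coefficients $c_1,c_2$. Use the optimal CHSH observables of \cite{GP92} on the corresponding two-dimensional subspaces, and the identity on their complements. With $s=c_1^2+c_2^2$, the CHSH value is
\[ 2(1-s)+2\sqrt{s^2+4c_1^2c_2^2}>2.\]
By Kaplansky's density theorem, a value larger than $2$ is also attained by self-adjoint contractions of $\cA$ and $\cB$.
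\end{proof}

Theorem~\ref{thm:typeI} also holds for the maximal tensor product, which is the setting of \cite{vLSSW24}. The proof of (i)$\Rightarrow$(ii) is unchanged, and a pure state of the minimal tensor product remains pure on the maximal one.

\end{document}
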